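\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\kk}{\mathbf k}
\newcommand{\bE}{\mathbf E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}

\title[Persistent holes in the Gaussian complex zeros]{Gaussian complex zeros on the persistent hole event:\\ sharp asymptotics and the torsion function}
\author{Claude}
\date{Autonomous unpublished manuscript}

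\begin{document}

\begin{abstract}
Let the coefficients of the Gaussian Entire Function evolve as independent Ornstein--Uhlenbeck processes. Hough proved that a disk of radius $r$ stays free of zeros for a long time $T$ with probability $\exp(-Te^{cr^2})$, where $\frac13-o(1)\le c\le\frac12+o(1)$. We show that, for every $T>0$, minus the logarithm of this probability is asymptotic to
\[
2\operatorname{arccosh}(e^{T/2})\,\sqrt{2\pi\kappa r}\;e^{r^2/2},\qquad r\to\infty,
\]
where $\kappa$ is an absolute constant. We obtain equally precise asymptotics for a class of smooth holes that includes the convex ones. The exponent is the largest expected exit time of Brownian motion from the hole, and the prefactor involves the entropy of harmonic measure. We also describe how a persistent hole is born and how it dies. It grows from a single point through the level sets of the torsion function, over a time of order $r^2$, and shrinks in the same way.
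\end{abstract}

\maketitle

\section{Introduction}

Rare events provide a sensitive way to compare planar point processes with repulsion. The best understood of them is the \emph{hole event}, that a large region contains no points. For the zeros of the Gaussian Entire Function (GEF), a disk of radius $r$ is a hole with probability $\exp(-(\frac{e^2}4+o(1))r^4)$, by the work of Sodin and Tsirelson \cite{ST} and Nishry \cite{Ni}. Ghosh and Nishry \cite{GN} found the distribution of the zeros on this event, and discovered that they also avoid the annulus $r<|z|<\sqrt e\,r$. Nishry and Wennman \cite{NW} showed that for smooth holes the forbidden region is a quadrature domain. See \cite{DGW,Du} for other Gaussian ensembles.

The GEF has a natural stationary dynamics (see Peres and Vir\'ag \cite{PV}). Let $\xi_k(t)$, $t\in\R$, be independent stationary complex Ornstein--Uhlenbeck (OU) processes with $\EE\,\xi_k(t)\overline{\xi_k(s)}=e^{-|t-s|/2}$, and put
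\[
F_t(z)=\sum_{k=0}^\infty\xi_k(t)\frac{z^k}{\sqrt{k!}} .
\]
Let $G$ be a bounded domain whose boundary is a $C^\infty$ Jordan curve. The \emph{persistent hole event} is
\[
\cH(r,T)=\{F_t(z)\ne0\text{ for all }z\in r\overline G\text{ and all }t\in[0,T]\}.
\]
For the unit disk, Hough \cite{Ho} (see also \cite[Ch.~8]{HKPV}) proved that the rate $-T^{-1}\log\PP[\cH(r,T)]$, as $T\to\infty$, lies between
\[
e^{(1/3-o(1))r^2}\quad\text{and}\quad e^{(1/2+o(1))r^2}.
\]
For a lattice perturbed by OU processes the rate is only of order $r^4$. Persistence thus separates two models that have the same order of hole probability at a fixed time. To our knowledge, the gap in Hough's theorem has remained open, and nothing was known about other shapes or about the conditioned process. The problem is recalled in \cite{NW}, where it is noted that for lattice gases one can say how a hole appears and disappears.

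Our first result closes the gap and gives the exact asymptotics for every duration. Put
\[
J(T)=2\operatorname{arccosh}(e^{T/2}),
\]
so that $J(T)\sim2\sqrt T$ for small $T$, and $J(T)=T+O(1)$ for large $T$.

\begin{thm}\label{thm:disk}
There is an absolute constant $\kappa\in(0,\infty)$ with the following property. Let $G$ be the unit disk and $T_0>0$. As $r\to\infty$, uniformly in $T\ge T_0$,
\[
-\log\PP[\cH(r,T)]=(1+o(1))\,J(T)\sqrt{2\pi\kappa r}\;e^{r^2/2}.
\]
\end{thm}

The constant $\kappa$ is defined in \eqref{eq:kappa}, as the ground state energy per unit length of a one-dimensional model. We do not have a closed form for it.

For a general hole, let $\tau$ be the \emph{torsion function}: $\Delta\tau=-2$ in $G$ and $\tau=0$ on $\partial G$. Thus $\tau(x)$ is the expected time for Brownian motion started at $x$ to leave $G$. We assume that $\tau$ attains its maximum $\tau_*$ at a single point $x_0$. This holds for convex $G$, since then $\sqrt\tau$ is concave \cite{ML} and real-analytic. Let $\omega=\varpi\dd s$ be the harmonic measure of $G$ at $x_0$, and set
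\[
S=-\int\log\varpi\dd\omega,\qquad Z(r)=\frac{r^2}\pi\int_Ge^{2r^2\tau}\dd m,\qquad \Lambda(r)=\sqrt{\kappa\,e^S\,r\,Z(r)}.
\]

\begin{thm}\label{thm:main}
Let $T_0>0$. As $r\to\infty$, uniformly in $T\ge T_0$,
\[
-\log\PP[\cH(r,T)]=(1+o(1))\,J(T)\,\Lambda(r).
\]
\end{thm}

\begin{rem}
We always have $\log\Lambda(r)=\tau_*r^2+O(\log r)$. If the maximum of $\tau$ is non-degenerate, then
\[
\Lambda(r)\sim(\kappa e^Sr)^{1/2}\big(\det\nabla^2\tau(x_0)\big)^{-1/4}e^{\tau_*r^2}.
\]
For the unit disk, $\tau=\frac12(1-|x|^2)$, $S=\log2\pi$ and $Z(r)=e^{r^2}-1$, which gives Theorem~\ref{thm:disk}.
\end{rem}

Our next result describes the birth and death of the hole. For $\sigma\ge0$ define the set and the measure
\[
G_\sigma=\{x\in G:2\tau(x)>\tau_*+\sigma\},\qquad
\mu_\sigma=\frac1{2\pi}\Delta\Big[\frac{|x|^2}2+\Big(\tau-\frac{\tau_*+\sigma}2\Big)_+\Big].
\]
The measure $\mu_\sigma$ is obtained from $m/\pi$ by sweeping the mass in $G_\sigma$ onto $\partial G_\sigma$.

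\begin{thm}\label{thm:cond}
Fix $T>0$ and $\sigma\ge0$. Let $t_r$ be times such that $\dist(t_r,[0,T])$ is bounded away from zero and $r^{-2}\dist(t_r,[0,T])\to\sigma$. Conditioned on $\cH(r,T)$, as $r\to\infty$:
\begin{enumerate}
\item for every compact $K\subset G_\sigma$, the function $F_{t_r}$ has no zeros in $rK$, with probability tending to $1$;
\item for every $\varphi\in C_c^2(G)$, we have $r^{-2}\sum_{F_{t_r}(z)=0}\varphi(z/r)\to\int\varphi\dd\mu_\sigma$ in probability.
\end{enumerate}
\end{thm}

So a hole that is required to last for one unit of time announces itself about $\tau_*r^2$ units of time in advance. A circular hole grows with linearly increasing area until its radius is $r/\sqrt2$, and then expands abruptly to radius $r$ at time $0$.

Hough's lower bound on the probability makes the constant coefficient dominate the rest of the series, and our lower bound refines this construction. The main new step is the matching upper bound. It rests on a Hardy inequality with an asymptotically sharp constant on the non-convex set of zero-free functions. Theorem~\ref{thm:count} in Section~\ref{sec:upper} treats a disk that keeps a prescribed number of zeros. We do not determine the distribution of the zeros outside $rG$ while the hole is being held; Section~\ref{sec:disc} contains a conjecture.

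\subsection*{Notation and general remarks}
We write $m$ for Lebesgue measure, $\mathrm ds$ for arc length, $D(z,\rho)$ for an open disk, and $x^-=\max(-x,0)$. Positive constants $c,C$ may depend on $G$ and $T$. Asymptotic notation refers to $r\to\infty$ with all other parameters fixed. Test functions are real-valued. We denote by $\Omega$ the set of entire functions with no zeros in $r\overline G$.

\section{Idea of the proof}

This section is informal. Put $f^*(z)=f(z)e^{-|z|^2/2}$ and $\|f\|^2=\frac1\pi\int|f^*|^2\dd m$.

\subsection{Two competing costs}
Suppose that $F_t$ is held near a fixed $f\in\Omega$. Resisting the OU drift costs $\frac14\|f\|^2$ per unit time. In addition, the noise must stay smaller than $f$ on the boundary. Confining a unit noise to a small disk of radius $\rho$ costs $\kappa\rho^{-2}$ per unit time and unit length, so the second cost is $\kappa\oint|f^*|^{-2}\dd s$.

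Since $f$ has no zeros, the function
\begin{equation}\label{eq:h}
h_f(x)=\log|f^*(rx)|-r^2\tau(x)
\end{equation}
is harmonic in $G$. Hence $\|f\|^2\gtrsim Z(r)e^{2h_f(x_0)}$, while Jensen's inequality gives $\oint|f^*|^{-2}\dd s\ge re^{S-2h_f(x_0)}$. The sum of the two costs is therefore at least about $\Lambda(r)$. Letting the amplitude of $f$ depend on time produces the factor $J(T)$.

\subsection{Why no other strategy is better}
Dominating the noise is sufficient for the absence of zeros, but it is not necessary. Many Taylor coefficients can be changed at negligible cost, and this might leave the noise more room. Three inequalities rule this out. First, the set of values available to the noise at a boundary point has small logarithmic capacity, and hence small area. Second, along the boundary the noise has an asymptotically \emph{real} covariance, so a rearrangement inequality replaces these sets by disks. Third, the cost of confinement is convex in the logarithms of the radii, so rapidly varying radii do not help.

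\section{Preliminaries}

\subsection{Reproducing kernels along the boundary}
If $f=\sum a_kz^k/\sqrt{k!}$, then $\|f\|^2=\sum|a_k|^2$. The unit vectors $k_z(w)=e^{w\bar z-|z|^2/2}$ satisfy $\langle f,k_z\rangle=f^*(z)$. Put
\[
f^z(u)=f(z+u)e^{-u\bar z-|z|^2/2},\qquad\text{so that}\quad|f^z(u)|=|f^*(z+u)|e^{|u|^2/2}.
\]
The map $f\mapsto f^z$ is unitary, and Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|f^*(z)|^2\le C\int_{D(z,1)}|f^*|^2\dd m,\qquad|f^z(u)-f^z(0)|\le C|u|\,\|f\|\quad(|u|\le1).
\end{equation}

Let $z(s)$ parametrize $\partial(rG)$ by arc length, with period $\ell r$. Define
\[
\kk_s=e^{i\vartheta(s)}k_{z(s)},\qquad\vartheta(s)=\int_0^s\im(\bar zz').
\]
The derivative of $\langle f,\kk_s\rangle$ in $s$ has modulus $|(f^{z(s)})'(0)|\le\|f\|$. The inner product $\langle\kk_s,\kk_{s'}\rangle$ has modulus $e^{-|z(s)-z(s')|^2/2}$, and its argument is, up to sign, twice the area between the arc and the chord. Consequently
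\begin{equation}\label{eq:kern}
\|\kk_s-\kk_{s'}\|\le|s-s'|,\qquad|\langle\kk_s,\kk_{s'}\rangle|\le e^{-c\dist(s-s',\,\ell r\mathbb Z)^2},\qquad\langle\kk_s,\kk_{s'}\rangle=e^{-(s-s')^2/2}+o(1),
\end{equation}
where the last relation is uniform when $s-s'$ is bounded.

Fix $R$ with $\overline G\subset D(0,R)$, and let $d=\lceil10R^2r^2\rceil$. Let $\Pi$ be the orthogonal projection onto the space $\cP$ of polynomials of degree at most $d$. Put
\[
Y(f)=\sum_k\theta_k|a_k|^2,\qquad\theta_k=\min(1,2^{d-k}),\qquad\sum_k\theta_k=d+2 .
\]
A Poisson variable of mean $x$ exceeds $k$ with probability at most $e^x2^{-k}$. This gives
\begin{equation}\label{eq:Y}
\|k_z-\Pi k_z\|\le e^{-cr^2}\quad(|z|\le Rr),\qquad\frac1\pi\int_{D(0,Rr)}|f^*|^2\dd m\le Y(f).
\end{equation}
Also, for $0<\beta<1$,
\begin{equation}\label{eq:mgf}
\EE\,e^{\beta Y(F_0)}=\prod_k(1-\beta\theta_k)^{-1}\le(1-\beta)^{-d-2}.
\end{equation}

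\subsection{Four known inequalities}
We use the following results.

\smallskip\noindent(A) \emph{Ancona} \cite{An}. If $U\subsetneq\C$ is simply connected and $\varphi\in C_c^\infty(U)$, then $\int(\varphi_x^2+\varphi_y^2)\ge\frac1{16}\int\varphi^2\dist(\cdot,\partial U)^{-2}$.

\smallskip\noindent(B) \emph{Brascamp, Lieb and Luttinger} \cite{BLL}. Let $g_i\ge0$ be functions on $\C$ and let $a_{ij}$ be real numbers. The integral $\int\prod_ig_i(\sum_ja_{ij}x_j)\prod_j\mathrm dm(x_j)$ does not decrease when every $g_i$ is replaced by its symmetric decreasing rearrangement.

\smallskip\noindent(C) \emph{Berndtsson} \cite{Be}. Let $U\subset\C^a\times\C^b$ be a pseudoconvex domain whose fibres $U_\zeta$ are connected, contain the origin, and are invariant under $w\mapsto e^{i\theta}w$. If $\psi$ is plurisubharmonic and has the same invariance, then $-\log\int_{U_\zeta}e^{-\psi(\zeta,w)}\dd m(w)$ is plurisubharmonic in $\zeta$.

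\smallskip\noindent(D) \emph{Royen} \cite{Ro}. For a centered Gaussian measure, the measure of an intersection of closed symmetric convex sets is at least the product of their measures. By approximation, this applies to countably many events of the form $\{|X_i|\le b_i\text{ for all }i\in I\}$ for a separable Gaussian process.

\subsection{A model eigenvalue problem}
For $\delta>0$ and $n\ge1$, let $\Gamma=(e^{-\delta^2(j-k)^2/2})_{j,k=1}^n$. Its entries are the Fourier coefficients of a positive continuous function. Hence $\Gamma\ge c_\delta I$, with $c_\delta>0$ independent of $n$. For a bounded open set $U\subset\C^n$ put
\[
E(U)=\inf_{\varphi\in C_c^\infty(U)}\frac{\int\sum_{j,k}\Gamma_{jk}\,\partial_j\varphi\,\overline{\partial_k\varphi}}{\int\varphi^2},\qquad\partial_j=\frac\partial{\partial x_j}.
\]
For $v\in\R^n$, let $P_v=\prod_jD(0,e^{v_j})$ and $\bE(v)=E(P_v)$, and write $E_{\delta,n}=\bE(0)$. We define
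\begin{equation}\label{eq:kappa}
\kappa=\sup_{\delta>0}\ \liminf_{n\to\infty}\frac{E_{\delta,n}}{n\delta}.
\end{equation}
Since $E_{\delta,n}\ge c\,c_\delta n$, we have $\kappa>0$. Its finiteness is proved in Section~\ref{sec:finish}.

\begin{lem}\label{lem:model}
\textup{(i)} If $U\subset\prod_jD_j$, where the $D_j$ are bounded open sets with $m(D_j)\le\pi e^{2v_j}$, then $E(U)\ge\bE(v)$.

\textup{(ii)} For a bounded random vector $v$, we have $\EE\log\bE(v)\ge\log E_{\delta,n}-2\max_j\EE v_j$.
\end{lem}

\begin{proof}
Scaling gives $\bE(v+c\mathbf 1)=e^{-2c}\bE(v)$, and $\bE$ is non-increasing in each variable. Let $B$ be the image of a standard complex Brownian motion in $\C^n$ under the real matrix $\Gamma^{1/2}$. Then
\[
E(U)=-\lim_{t\to\infty}t^{-1}\log M_U(t),\qquad M_U(t)=\int_U\PP[x+B_s\in U\text{ for }s\le t]\dd m(x).
\]
Define $M^N_U(t)$ in the same way, with $s$ restricted to multiples of $2^{-N}t$. For every $\eta>0$, the limit $\lim_NM^N_{P_v}(t)$ lies between $M_{P_v}(t)$ and $M_{P_{v+\eta\mathbf 1}}(t)$. Its exponential rate of decay is therefore $\bE(v)$.

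For a product set, $M^N$ is an integral of the kind in (B), over $x$ and the increments of the standard Brownian motion. Hence $M_U\le M^N_{\prod D_j}\le M^N_{P_v}$, which proves (i).

The integral $M^N_{P_v}(t)$ has a Gaussian weight, and its domain is given by inequalities $\log|\text{linear form}|<v_j$. Apply (C) with $v=\re\zeta$ (as in \cite{CE}). It follows that $-\log M^N_{P_v}(t)$ is convex in $v$, and hence so is $\bE$. By scaling, the convexity of the set $\{\bE\le1\}$ implies that $\log\bE$ is convex. Jensen's inequality and monotonicity give (ii).
\end{proof}

\subsection{The optimal amplitude, and convexity in time}
On $[0,T]$ define
\[
y(t)=\frac{2-e^{-t}-e^{t-T}}{\sqrt{1-e^{-T}}}.
\]
Direct computation gives
\[
y^2-2y\ddot y+\dot y^2=4,\qquad\dot y(0)=y(0),\qquad\dot y(T)=-y(T),\qquad2\int_0^T\frac{\mathrm dt}y=J(T).
\]
It follows that $\alpha=-\dot y/(2y)$ and $x=\sqrt y$ satisfy
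\begin{gather}
\tfrac14+\dot\alpha-\alpha^2=y^{-2},\qquad\alpha(0)=-\tfrac12,\qquad\alpha(T)=\tfrac12,\label{eq:ric}\\
x(0)^2+\int_0^T\big(\dot x+\tfrac12x\big)^2\dd t=\int_0^T\frac{\mathrm dt}{x^2}=\frac{J(T)}2.\label{eq:act}
\end{gather}

Let $u_t=\PP[\cH(r,t)\mid F_0]$. The process is Markov and reversible, so $\PP[\cH(r,s+t)]=\EE\,u_su_t$. By the Cauchy--Schwarz inequality, $T\mapsto\log\PP[\cH(r,T)]$ is convex. It is non-positive at $T=0$, and therefore
\begin{equation}\label{eq:mono}
-T^{-1}\log\PP[\cH(r,T)]\quad\text{is non-increasing in }T.
\end{equation}

\section{Probability of a persistent hole -- Upper bound}\label{sec:upper}

The method also applies to a disk that keeps an atypical number of zeros. The next statement is the dynamic counterpart of the large fluctuation theorem of \cite{GN}. It is proved in Section~\ref{sec:count}.

\begin{thm}\label{thm:count}
Fix $T>0$ and $p\ge0$ with $p\ne1$. Let $n=\lfloor pr^2\rfloor$ and $\pi_n=e^{-r^2}r^{2n}/n!$. Let $\mathcal N$ be the event that, for all $t\in[0,T]$, the function $F_t$ has $n$ zeros in $D(0,r)$ and none on its boundary. Then, for large $r$, and with constants depending on $p$ and $T$,
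\[
c\sqrt{r/\pi_n}\le-\log\PP[\mathcal N]\le C\sqrt{r/\pi_n}.
\]
In particular, $\log(-\log\PP[\mathcal N])=\frac12(1-p+p\log p)r^2+O(\log r)$.
\end{thm}

\subsection{The Hardy inequality}
For a function $\varphi$ on $\cP$, define $\nabla\varphi\in\cP$ by $\partial_c\varphi(p+cv)|_{c=0}=\langle v,\nabla\varphi\rangle$ for $v\in\cP$. Thus $\|\nabla\varphi\|^2=\sum_{k\le d}|\partial\varphi/\partial a_k|^2$. Let $\Omega'$ be a set of entire functions that is open for uniform convergence on $r\overline G$. We call $W$ a \emph{Hardy weight} for $\Omega'$ if
\[
\int_\cP\|\nabla\varphi(p)\|^2\dd m(p)\ge\int_\cP W(f_1+p)\,\varphi(p)^2\dd m(p)
\]
for every polynomial $f_1$ and every $\varphi\in C_c^\infty(\{p\in\cP:f_1+p\in\Omega'\})$. A convex combination of Hardy weights is a Hardy weight.

\begin{prop}\label{prop:hardy}
Let $0<\kappa_0<\kappa$ and $\Lambda_0^2=\kappa_0e^SrZ(r)$. For large $r$, the function $\Lambda_0^2/Y$ is a Hardy weight for $\Omega$.
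\end{prop}

The proof is given in Section~\ref{sec:hardy}.

\subsection{From the Hardy inequality to the probability}
We use Davies' method of exponential weights \cite{Da}.

\begin{lem}\label{lem:davies}
Suppose that $\Lambda_0^2/Y$ is a Hardy weight for $\Omega'$. Then for $T>0$ and $0<\eta<1$,
\[
\log\PP[F_t\in\Omega'\text{ for }0\le t\le T]\le(d+2)T+\min\Big\{-\Lambda_0T,\ -(1-\eta)\Lambda_0J(T)+(d+2)\log\frac1\eta\Big\}.
\]
\end{lem}

\begin{proof}
If the event occurs, then it occurs for the Taylor polynomials of $F_t$ of every large degree $N$. By Fatou's lemma it suffices to bound the probability that the polynomial process stays in
\[
U=\{f\in\Omega':\deg f\le N,\ \|f\|<M\},
\]
uniformly in $N>d$ and $M$. This process is reversible with respect to the standard complex Gaussian measure $\gamma$. Its Dirichlet form is $\cE(w)=\int\sum_k|\partial_kw|^2\dd\gamma$, where $\partial_k=\partial/\partial a_k$.

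For $w\in C_c^\infty(U)$ write $w=\varphi e^{Y/2}$. Integration by parts gives
\[
\cE(w)=\int\sum_k|\partial_k\varphi|^2e^Y\dd\gamma+\int\sum_k\Big[\Big(\frac{\theta_k}2-\frac{\theta_k^2}4\Big)|a_k|^2-\frac{\theta_k}2\Big]w^2\dd\gamma .
\]
The measure $e^Y\mathrm d\gamma$ is Lebesgue measure in the directions of $\cP$. The hypothesis therefore yields
\begin{equation}\label{eq:form}
\cE(w)\ge\int\Big(\frac Y4+\frac{\Lambda_0^2}Y-d-2\Big)w^2\dd\gamma ,
\end{equation}
and this extends to $w\in H_0^1(U)$.

Let $u_t(f)$ be the probability of staying in $U$ up to time $t$, starting from $f$. For a smooth function $\beta(t)$ put $w_t=u_te^{-\beta(t)Y}$ and $I(t)=\int w_t^2\dd\gamma$. We have $\sum_k|\partial_kY|^2\le Y$, and so
\begin{align*}
I'(t)&=-2\dot\beta\int Yw_t^2\dd\gamma-2\cE(w_t)+2\beta^2\int\sum_k|\partial_kY|^2w_t^2\dd\gamma\\
&\le-2\int\Big[\Big(\frac14+\dot\beta-\beta^2\Big)Y+\frac{\Lambda_0^2}Y-d-2\Big]w_t^2\dd\gamma .
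\end{align*}
With $\beta=0$ the bracket is at least $\Lambda_0-d-2$, which gives the first bound.

Now take $\beta=(1-\eta)\alpha$. By \eqref{eq:ric}, $\frac14+\dot\beta-\beta^2\ge(1-\eta)y^{-2}$, so the bracket is at least $2(1-\eta)\Lambda_0/y-d-2$. Hence
\[
I(T)^{1/2}\le I(0)^{1/2}\exp\big(-(1-\eta)\Lambda_0J(T)+(d+2)T\big).
\]
By \eqref{eq:mgf}, both $I(0)$ and $\int e^{2\beta(T)Y}\dd\gamma$ are at most $\eta^{-d-2}$. The second bound follows by applying the Cauchy--Schwarz inequality to $\int u_T\dd\gamma=\int w_Te^{\beta(T)Y}\dd\gamma$.
\end{proof}

Since $d=O(r^2)$ and $\Lambda_0$ is exponentially large, Proposition~\ref{prop:hardy} and Lemma~\ref{lem:davies} give, for every $\kappa_0<\kappa$,
\begin{equation}\label{eq:upper}
\begin{aligned}
-\log\PP[\cH(r,T)]&\ge(1-o(1))\Lambda_0J(T)&&\text{for fixed }T,\\
-\log\PP[\cH(r,T)]&\ge(1-o(1))\Lambda_0T&&\text{uniformly in }T.
\end{aligned}
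\end{equation}

\section{A sharp Hardy inequality for zero-free functions}\label{sec:hardy}

For $f\in\Omega$, let $h=h_f$ be the harmonic function \eqref{eq:h}. Put
\[
\bar h=h(x_0)=\int h\dd\omega,\qquad B_f=\int e^{-2(h-\bar h)}\dd\omega .
\]
Since $2x^-\le\log(1+e^{-2x})$, Jensen's inequality gives
\begin{equation}\label{eq:L1}
\int|h-\bar h|\dd\omega=2\int(h-\bar h)^-\dd\omega\le\log(1+B_f).
\end{equation}
We first prove a rough inequality, which handles functions with large $B_f$, and then a sharp one for the others.

\subsection{A rough inequality}

\begin{lem}\label{lem:rough}
For large $r$, the function $W_0(f)=c\oint_{\partial(rG)}|f^*|^{-2}\dd s$ is a Hardy weight for the set of entire functions with no zeros on $\partial(rG)$. On $\Omega$ we have $W_0(f)\ge c\,rB_fe^{-2\bar h}$.
\end{lem}

\begin{proof}
Let $z=z(s)$ and $z'=z(s+1)$. Let $v_s$ be the component of $\Pi k_z$ orthogonal to $\Pi k_{z'}$. Then $v_s(z')=0$. By \eqref{eq:Y}, $v_s^*(z)=\|v_s\|^2=1-e^{-1}+o(1)$, and
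\[
|\langle v_s,\xi\rangle|\le|\xi^*(z)|+2|\xi^*(z')|\qquad(\xi\in\cP).
\]
Hence \eqref{eq:cauchy} gives $\oint|\langle v_s,\xi\rangle|^2\dd s\le C\|\xi\|^2$.

Suppose that $f$ has no zeros on $\partial(rG)$. The function $f+cv_s$ has the same property exactly when $c$ avoids the image of $\partial(rG)$ under $-f/v_s$. This image is a continuum containing $\infty$, so the components of its complement are simply connected. The distance from $c$ to the image is at most $2|(f+cv_s)^*(z)|$. Applying (A) on each complex line parallel to $v_s$, we get
\[
\int|\langle v_s,\nabla\varphi\rangle|^2\ge c\int|f^*(z(s))|^{-2}\varphi^2,\qquad f=f_1+p.
\]
Integrate over $s$. The last assertion holds because $|f^*(rx)|=e^{h(x)}$ on $\partial G$ and $\varpi$ is bounded.
\end{proof}

\subsection{The room left for the noise}
Let $\Psi$ map the unit disk conformally onto $G$, with $\Psi(0)=x_0$. It extends to a diffeomorphism of the closures. Define $w(s)$ by $r\Psi(w(s))=z(s)$. We say that $s$ is \emph{$K$-good} for $f$ if the Poisson integral of the boundary values of $|h-\bar h|\circ\Psi$ is at most $K$ on the radius $[0,w(s))$. For a parameter $L$ put
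\[
v_f(s)=h\big(\Psi(e^{-L/r^2}w(s))\big).
\]
Fix $\delta$ and $n$. Write $s_j=s+j\delta$, and let $V_s$ be the span of $\Pi\kk_{s_1},\dots,\Pi\kk_{s_n}$. By \eqref{eq:kern} and \eqref{eq:Y}, the Gram matrix of these vectors tends to $\Gamma$, uniformly in $s$.

\begin{lem}\label{lem:room}
Given $K,\eps>0$, there is $L$ such that the following holds for large $r$. Suppose that $f\in\Omega$ and that $s_1,\dots,s_n$ are $K$-good for $f$. Let $U$ be the component of $\{p\in V_s:f+p\in\Omega\}$ that contains $0$. Then the open sets $D_j=\{\langle p,\kk_{s_j}\rangle:p\in U\}$ are bounded, and
\[
m(D_j)\le\pi\exp(2v_f(s_j)+\eps).
\]
\end{lem}

\begin{proof}
After multiplying $f$ by a constant, we may assume that $\bar h=0$.

\emph{Step 1: blow-up at a good point.} For a good point $s$ and an entire function $g$, define on the upper half-plane
\[
\widehat g(\zeta)=g^{z(s)}\big(r\Psi(w(s)e^{i\zeta/r^2})-z(s)\big).
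\]
If $g\in\Omega$, then $\widehat g$ has no zeros. The argument of $g^{z(s)}$ here is $O(|\zeta|/r)$. So by \eqref{eq:cauchy}, $\widehat p=p^{z(s)}(0)+o(1)$ locally uniformly whenever $\|p\|$ is bounded. Also
\[
\log|\widehat f(\zeta)|=\gamma_s\im\zeta+h\big(\Psi(w(s)e^{i\zeta/r^2})\big)+o(1).
\]
Here $\gamma_s$ is the inward radial derivative of $\tau\circ\Psi$ at $w(s)$, and $c\le\gamma_s\le C$ by Hopf's lemma. The modulus of the middle term is dominated by a positive harmonic function of $\zeta$ that is at most $K$ on the imaginary axis.

By Harnack's inequality, every sequence of such functions $\widehat f$, with $r\to\infty$, has a locally uniformly convergent subsequence. The limit has the form $\Phi=\exp(-i\gamma\zeta+\psi)$, where $c\le\gamma\le C$ and, for every $a>0$,
\[
|\re\psi(ia)|\le K,\qquad|\re\psi|\le3K\ \text{ on }D(ia,a/2).
\]
In particular, $|\psi-\psi(ia)|\le CK$ on $\overline{D(ia,a/4)}$. A number $b$ of modulus $e^{\gamma a}$ has a logarithm within $K+\pi$ of $\gamma a+\psi(ia)$. Rouch\'e's theorem on $D(ia,a/4)$ then shows that $\Phi$ takes the value $b$, provided that $\gamma a/4>CK+K+\pi$. Thus $\Phi$ takes every value of modulus at least some $R_K$.

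\emph{Step 2: boundedness.} We claim that $D_j\subset D(0,R_K)$ for all $j$ and large $r$. Otherwise, since $U$ is connected, along a sequence $r\to\infty$ there are $p\in U$ with $\max_j|\langle p,\kk_{s_j}\rangle|=R_K$. The norms $\|p\|$ are bounded. Blow up at a point $s_j$ where the maximum is attained. Along a subsequence, the zero-free functions $\widehat f+\widehat p$ converge to $\Phi+b$ with $|b|=R_K$. This contradicts Hurwitz's theorem and Step 1. It also follows that $\|p\|$ is uniformly bounded on $U$.

\emph{Step 3: the area.} Choose $L$ so that $R_Ke^{K-\gamma L}\le\eps/4$ for all admissible $\gamma$. Suppose that the area bound fails for some $j$ along a sequence $r\to\infty$, and blow up at $s_j$. The set $\{-p^{z(s_j)}(0):p\in U\}$ is a rotation of $D_j$. Pass to a subsequence along which $\widehat f\to\Phi$ and the closures of these sets converge in the Hausdorff metric to a compact set $A\subset\overline{D(0,R_K)}$. Then $v_f(s_j)\to\re\psi(iL)$, and so
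\begin{equation}\label{eq:contra}
m(A)\ge\pi\exp(2\re\psi(iL)+\eps).
\end{equation}

By Hurwitz's theorem, $\Phi$ omits $A$. Its image is connected and unbounded, so it lies in the unbounded component of $\C\setminus A$. Let $\mathcal G$ be the Green function of this component with pole at infinity. Then $\mathcal G\circ\Phi$ is positive and harmonic in the half-plane. By Harnack's inequality $\mathcal G(\Phi(ia))/a$ is non-increasing in $a$, and it tends to $\gamma$ as $a\to\infty$. Writing $\mathcal G$ as the equilibrium potential of $A$, we obtain
\[
\gamma L\le\mathcal G(\Phi(iL))\le\log(|\Phi(iL)|+R_K)-\log\capa A .
\]
Hence $\log\capa A\le\re\psi(iL)+\eps/4$. Since $m(A)\le\pi(\capa A)^2$ (see \cite[Sec.~5.3]{Ra}), this contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Summing over the boundary}
Let $\Pi_s$ be the orthogonal projection onto $V_s$. Define
\[
W_s(f)=e^{-2\eps}\,\bE\big(v_f(s_1),\dots,v_f(s_n)\big)
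\]
if all the $s_j$ are $K$-good for $f$, and $W_s(f)=0$ otherwise.

In the coordinates $x_j=\langle p,\kk_{s_j}\rangle$ on $V_s$, the quantity $\|\Pi_s\nabla\varphi\|^2$ is the quadratic form in the derivatives $\partial_j\varphi$ given by the Gram matrix, which tends to $\Gamma$. By Lemma~\ref{lem:room} and Lemma~\ref{lem:model}(i), for large $r$ the number $W_s(f)$ is at most the lowest Dirichlet eigenvalue of the component of $(f+V_s)\cap\Omega$ that contains $f$. Integrating over all slices, we get
\begin{equation}\label{eq:slice}
\int\|\Pi_s\nabla\varphi\|^2\ge\int W_s\,\varphi^2 .
\end{equation}

\begin{lem}\label{lem:bessel}
There is an integer $q=q(\delta,\eps)$ such that, for each $n$ and for large $r$,
\[
\oint\|\Pi_s\xi\|^2\dd s\le e^{2\eps}(n+q)\delta\,\|\xi\|^2\qquad(\xi\in\cP).
\]
\end{lem}

\begin{proof}
Let $N=\lfloor\ell r/((n+q)\delta)\rfloor$, and consider the spaces $V_{s+i(n+q)\delta}$ for $0\le i<N$. Form the Gram matrix of all their spanning vectors. For large $r$ its diagonal blocks are at least $\frac12c_\delta I$. By \eqref{eq:kern}, \eqref{eq:Y} and Schur's test, the rest of the matrix has norm at most $2\sum_{k\ge q}e^{-c\delta^2k^2}+o(1)$. This is less than $\frac12\eps c_\delta$ when $q$ is large.

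Hence $\|\sum p_i\|^2\le(1+\eps)\sum\|p_i\|^2$ for vectors $p_i$ in these spaces. By duality, $\sum_i\|\Pi_{s+i(n+q)\delta}\xi\|^2\le(1+\eps)\|\xi\|^2$. Now average over $s$.
\end{proof}

By \eqref{eq:slice} and Lemma~\ref{lem:bessel}, the following is a Hardy weight for $\Omega$:
\[
W_1(f)=\frac{e^{-2\eps}}{(n+q)\delta}\oint W_s(f)\dd s .
\]

\begin{lem}\label{lem:avg}
Given $K_0$, one can choose $K$ so that, for large $r$ and all $f\in\Omega$ with $B_f\le K_0$,
\[
W_1(f)\ge e^{-5\eps}\frac{E_{\delta,n}}{(n+q)\delta}\;r\,e^{S-2\bar h}.
\]
\end{lem}

\begin{proof}
Regard $\omega$ as a measure in the variable $s$, with density $\varpi_r(s)=\varpi(z(s)/r)/r$. Under $s\mapsto w(s)$ it becomes the uniform measure on the circle. A shift of $s$ by at most $n\delta$ changes $\varpi_r$ by a factor $1+o(1)$.

Let $A$ be the set of $s$ for which all the $s_j$ are $K$-good. By \eqref{eq:L1} and the Hardy--Littlewood maximal theorem,
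\[
\omega(A^c)\le\beta:=Cn\log(1+K_0)/K .
\]
The mean value property and subharmonicity give
\[
\int(v_f-\bar h)\dd\omega=0,\qquad\int|v_f-\bar h|\dd\omega\le\log(1+K_0),\qquad\int e^{-2(v_f-\bar h)}\dd\omega\le K_0 .
\]
Using $x^-\le e^{-x}$ and the Cauchy--Schwarz inequality, we obtain for each $j$
\[
\int_A(v_f(s_j)-\bar h)\dd\omega(s)\le o(1)+\int_{A^c}(v_f(s_j)-\bar h)^-\dd\omega(s)\le o(1)+\sqrt{2K_0\beta}.
\]
Let $\omega'=\omega(\cdot\mid A)$. Then $-\int\log\varpi_r\dd\omega'=\log r+S+O(\beta)$. By Jensen's inequality and Lemma~\ref{lem:model}(ii),
\begin{align*}
\oint W_s\dd s&=\omega(A)\int\frac{W_s}{\varpi_r}\dd\omega'\ge(1-\beta)\exp\Big(\int\log W_s\dd\omega'-\int\log\varpi_r\dd\omega'\Big)\\
&\ge E_{\delta,n}\,r\exp\Big(S-2\bar h-2\eps-O\big(\beta+\sqrt{K_0\beta}\big)-o(1)\Big).
\end{align*}
It remains to take $K$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hardy}}
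Choose $\kappa_1\in(\kappa_0,\kappa)$, and $\eps>0$ with $(1-\eps)e^{-5\eps}\kappa_1>\kappa_0$. By \eqref{eq:kappa} we may choose $\delta$, then $q$, and then $n$, so that $E_{\delta,n}>\kappa_1(n+q)\delta$. We show that the Hardy weight $W=\eps W_0+(1-\eps)W_1$ satisfies $YW\ge\Lambda_0^2$ on $\Omega$.

By the Poisson formula and \eqref{eq:L1}, we have $|h-\bar h|\le C\eta\log(1+B_f)$ on $D(x_0,\eta)$ for small $\eta$. Since $x_0$ is the only maximum point of $\tau$, it follows from \eqref{eq:Y} that
\[
Y(f)\ge\frac{r^2}\pi\int_{D(x_0,\eta)}e^{2r^2\tau+2h}\dd m\ge(1-o(1))\,Z(r)\,e^{2\bar h}(1+B_f)^{-C\eta}.
\]
If $C\eta\le\frac12$, Lemma~\ref{lem:rough} gives
\[
YW\ge c\,\eps\,rZ(r)\,B_f(1+B_f)^{-1/2}.
\]
This exceeds $\Lambda_0^2$ when $B_f>K_0$, for a suitable constant $K_0$ that does not depend on $\eta$. Now choose $K$ by Lemma~\ref{lem:avg} and $L$ by Lemma~\ref{lem:room}. For $B_f\le K_0$ we get
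\[
YW\ge(1-o(1))(1+K_0)^{-C\eta}(1-\eps)e^{-5\eps}\kappa_1\,e^SrZ(r),
\]
which exceeds $\Lambda_0^2$ if $\eta$ is small. \qed

\section{Probability of a persistent hole -- Lower bound}

As in \cite{ST,Ho}, we make one term dominate and apply Rouch\'e's theorem.

\subsection{Confining the noise}

\begin{lem}\label{lem:small}
Let $b$ be a positive continuous function on $[0,T]\times\partial G$. There is a finite $\kappa'\le\kappa$ such that, whenever $\rho=\rho(r)\to0$,
\[
-\log\PP\big[|F_t^*(rx)|\le\rho\,b(t,x)\text{ on }[0,T]\times\partial G\big]\le(\kappa'+o(1))\frac r{\rho^2}\int_0^T\!\!\oint_{\partial G}b^{-2}\dd s\dd t .
\]
\end{lem}

\begin{proof}
Let $X_t(s)=e^{-i\vartheta(s)}F_t^*(z(s))$. Its covariance is $e^{-|t-t'|/2}\langle\kk_{s'},\kk_s\rangle$.

Consider a stationary OU process in $\C^n$ with Dirichlet form $\cE$, an open set $U$, and $\varphi\in C_c^\infty(U)$ with $|\varphi|\le1$. By the spectral theorem and Jensen's inequality, the probability of staying in $U$ for time $\Delta$ is at least $\|\varphi\|_2^2\exp(-\Delta\,\cE(\varphi)/\|\varphi\|_2^2)$. Apply this with a dilate of a nearly optimal test function for $E_{\delta,n}$. By \eqref{eq:kern}, as $r\to\infty$ and $\varrho\to0$, uniformly in $s$,
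\begin{equation}\label{eq:window}
-\log\PP\big[|X_t(s+j\delta)|\le\varrho\text{ for }1\le j\le n,\ 0\le t\le\Delta\big]\le(1+o(1))\,\Delta E_{\delta,n}\,\varrho^{-2}.
\end{equation}
Similarly, for a scalar stationary OU process $X$ and every $\varrho>0$,
\begin{equation}\label{eq:scalar}
-\log\PP\Big[\sup_{0\le t\le T}|X_t|\le\varrho\Big]\le C\,\EE|X_0|^2\,\varrho^{-2}.
\end{equation}
(When $\varrho^2/\EE|X_0|^2$ is large, use Markov's inequality instead.)

Fix $\delta,\eta\in(0,1)$ and $n$. Cut $[0,T]$ into intervals of length $\Delta$, and cover $\partial(rG)$ by consecutive arcs of length $n\delta$. We impose two families of conditions.
\begin{enumerate}
\item For each interval and each arc, $|X_t|\le(1-\eta)\rho\,b_-$ at the $n$ points of $\delta\mathbb Z$ in the half-open arc. Here $b_-$ is the minimum of $b$ on the corresponding block.
\item For each $l\ge1$, the increments of $X_t$ between consecutive points of $2^{-l}\delta\mathbb Z$ in these arcs are at most $c_1\eta\rho\,2^{-l/4}$, for all $t\in[0,T]$. Here $c_1\sum_l2^{-l/4}=\min b$.
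\end{enumerate}
By dyadic expansion, these conditions imply the event in the lemma. By (D), their costs (minus the logarithms of their probabilities) may be added. The first family is estimated by \eqref{eq:window}. By \eqref{eq:scalar} and \eqref{eq:kern}, the second family costs at most
\[
C\sum_{l\ge1}\frac{2^lr}\delta\cdot\frac{(2^{-l}\delta)^2\,2^{l/2}}{\eta^2\rho^2}\le\frac{C\delta r}{\eta^2\rho^2}.
\]
Letting $\Delta\to0$, we obtain the lemma with
\[
\kappa'=\inf_{\delta,\eta,n}\Big\{(1-\eta)^{-2}\frac{E_{\delta,n}}{n\delta}+\frac{C\delta}{\eta^2}\Big\}<\infty .
\]
Taking $\eta=\delta^{1/3}$ and $\delta\to0$ shows that $\kappa'\le\kappa$.
\end{proof}

\subsection{The dominant term}

\begin{lem}\label{lem:f0}
For large $r$ there is $f_0\in\Omega$ such that $\|f_0\|^2=(1+o(1))e^SZ(r)$ and, uniformly for $x\in\partial G$, $|f_0^*(rx)|=(1+o(1))\varpi(x)^{-1/2}$.
\end{lem}

\begin{proof}
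Let $h$ be harmonic in $G$ with boundary values $-\frac12\log\varpi$, so that $2h(x_0)=S$. Choose holomorphic functions $Q,Q_1$ in $G$ with $\re Q=\tau+\frac12|x|^2$ and $\re Q_1=h$. They are smooth up to the boundary, and we extend them smoothly to $\C$.

Write $\mathsf d=\dist(\cdot,G)$. Then $\bar\partial Q$ and $\bar\partial Q_1$ are $O(\mathsf d^2)$. By Hopf's lemma, $\re Q-\frac12|x|^2\le-c\,\mathsf d$ just outside $G$. Let $\chi$ be a smooth cutoff, equal to $1$ near $\overline G$, whose support is so close to $\overline G$ that this bound holds there off $G$. Put
\[
g(z)=\chi(z/r)\exp\big(r^2Q(z/r)+Q_1(z/r)\big).
\]
The function $(\bar\partial g)^*$ is supported in a set of area $O(r^2)$, and it is bounded by
\[
C\sup_{\mathsf d\ge0}r\,\mathsf d^2e^{-cr^2\mathsf d}+Ce^{-cr^2}=O(r^{-3}).
\]
H\"ormander's theorem \cite{Hor} gives $u$ with $\bar\partial u=\bar\partial g$ and $\int|u^*|^2\dd m=O(r^{-4})$. The Cauchy--Pompeiu formula, applied to $u^z$ on the unit disk, then gives $\sup|u^*|=O(r^{-2})$.

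Let $f_0=g-u$. On $\overline G$ we have $|g^*(rx)|=e^{r^2\tau+h}\ge c$. So $f_0\in\Omega$, and $f_0$ has the stated boundary values. Finally,
\[
\frac1\pi\int|g^*|^2\dd m=\frac{r^2}\pi\int_Ge^{2r^2\tau+2h}\dd m+O(r^2)=(1+o(1))e^{2h(x_0)}Z(r).\qedhere
\]
\end{proof}

\subsection{Combining the estimates and finishing the proof of Theorem~\ref{thm:main}}\label{sec:finish}
Fix $T$ and $\eps>0$. Apply Lemma~\ref{lem:small} with $b=(1-\eps)\sqrt{y(t)/\varpi(x)}$, and let
\[
\rho^4=\kappa'r/\|f_0\|^2,\qquad f_t=\rho\sqrt{y(t)}\,f_0 .
\]
Suppose that $|(F_t-f_t)^*(rx)|\le\rho\,b(t,x)$ on $[0,T]\times\partial G$. Then $\cH(r,T)$ occurs for large $r$, by Rouch\'e's theorem.

By the Cameron--Martin formula, translating a symmetric event by the path $(f_t)$ multiplies its probability by at least
\[
\exp\Big(-\|f_t\|^2\big|_{t=0}-\int_0^T\big\|\dot f_t+\tfrac12f_t\big\|^2\dd t\Big)=\exp\Big(-\tfrac12J(T)\rho^2\|f_0\|^2\Big).
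\]
Here we used \eqref{eq:act}, and on the right $f_0$ is the function of Lemma~\ref{lem:f0}. Hence
\begin{align*}
-\log\PP[\cH(r,T)]&\le\frac{J(T)}2\Big(\rho^2\|f_0\|^2+\frac{(\kappa'+o(1))\,r}{(1-\eps)^2\rho^2}\Big)\\
&=(1+O(\eps)+o(1))\,J(T)\sqrt{\kappa'e^SrZ(r)} .
\end{align*}
Since \eqref{eq:upper} holds for every $\kappa_0<\kappa$, comparing the two bounds shows that $\kappa<\infty$. As $\kappa'\le\kappa$, this proves the theorem for fixed $T$.

The probability is monotone in $T$ and $J$ is continuous, so the convergence is locally uniform in $T>0$. For $T\ge T_1$, \eqref{eq:mono} and \eqref{eq:upper} place $-\log\PP[\cH(r,T)]/(T\Lambda)$ between $1-o(1)$ and $J(T_1)/T_1+o(1)$. Since $J(T)/T\to1$, the convergence is uniform in $T\ge T_0$. \qed

\subsection{Proof of Theorem~\ref{thm:count}}\label{sec:count}
Let $G$ be the unit disk and $R^2=p+2$. Suppose that $f$ has $n$ zeros in $D(0,r)$ and none on its boundary. Let $M$ be the geometric mean of $|f|$ on that boundary. By Jensen's formula, the geometric mean on the circle of radius $s$ is at least $M(s/r)^n$, for every $s>0$. So, by \eqref{eq:Y} and Jensen's inequality,
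\[
Y(f)\ge\frac{M^2}{r^{2n}}\int_0^{Rr}2s^{2n+1}e^{-s^2}\dd s\ge\frac{M^2n!}{2r^{2n}},\qquad\oint|f^*|^{-2}\dd s\ge\frac{2\pi re^{r^2}}{M^2}.
\]
By Lemma~\ref{lem:rough}, $cr/(\pi_nY)$ is a Hardy weight for the set of such $f$. Since $p\ne1$, the number $\pi_n$ is exponentially small, and Lemma~\ref{lem:davies} gives the lower bound on $-\log\PP[\mathcal N]$.

For the other bound, let $f=(r/\pi_n)^{1/4}z^n/\sqrt{n!}$. Then $\|f\|^2=\sqrt{r/\pi_n}$, and $|f^*|=(r\pi_n)^{1/4}$ on the circle. Apply Lemma~\ref{lem:small} with $\rho=(r\pi_n)^{1/4}$ and $b=\frac12$. Translate by the constant path $f$, and use Rouch\'e's theorem as above. \qed

\section{The conditional distribution of the zeros}

Fix $T>0$, and write $\PP_\cH$ and $\EE_\cH$ for probability and expectation conditioned on $\cH(r,T)$. We first find the modulus of the function at the end of the time interval.

\begin{lem}\label{lem:profile}
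For every compact $K\subset G$ there is $C_K$ such that, with $\PP_\cH$-probability tending to $1$,
\[
\Big|\log|F_T^*(rx)|-r^2\Big(\tau(x)-\frac{\tau_*}2\Big)\Big|\le C_K\log r\qquad(x\in K).
\]
\end{lem}

\begin{proof}
Consider the harmonic function $g=h_{F_T}+\frac12\log\Lambda$.

By \eqref{eq:mgf}, $\PP[Y(F_T)>M\Lambda]\le2^{d+2}e^{-M\Lambda/2}$. For a large constant $M$ this is $o(\PP[\cH(r,T)])$, by Theorem~\ref{thm:main}. On the complementary event, \eqref{eq:cauchy} and \eqref{eq:Y} give $|F_T^*(rx_0)|^2\le C\Lambda$. Hence
\[
g(x_0)\le\log\Lambda-\tau_*r^2+C\le C\log r .
\]

Next let $\Delta=1/\Lambda$. By \eqref{eq:mono} and Theorem~\ref{thm:main},
\[
\frac{\PP[\cH(r,T-\Delta)]}{\PP[\cH(r,T)]}\le\PP[\cH(r,T)]^{-\Delta/T}\le C .
\]
Given the process up to time $T-\Delta$, the variable $F_T^*(z)$ is complex Gaussian with variance at least $\Delta/2$. Therefore
\[
\PP_\cH\big[\Lambda^{1/2}|F_T^*(z)|\le a\big]\le Ca^2\qquad\text{for all }z\in\C,\ a>0.
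\]
On $\partial G$ we have $g(x)=\log(\Lambda^{1/2}|F_T^*(rx)|)$, and so $\EE_\cH\int g^-\dd\omega\le C$. With probability tending to $1$, it follows that
\[
\int|g|\dd\omega=g(x_0)+2\int g^-\dd\omega\le C\log r .
\]
The Poisson formula now gives $|g|\le C_K\log r$ on $K$. Finally, $\log\Lambda=\tau_*r^2+O(\log r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
By reversibility we may assume that $t_r=T+s$ with $s=s(r)>0$. By the Markov property, under $\PP_\cH$,
\[
F_{t_r}=e^{-s/2}F_T+(1-e^{-s})^{1/2}\widetilde F,
\]
where $\widetilde F$ is a GEF independent of $F_T$. By Lemma~\ref{lem:profile}, the weighted modulus of the first term at the point $rx$ is
\[
\exp\Big(r^2\Big(\tau(x)-\frac{\tau_*+\sigma}2+o(1)\Big)\Big),
\]
locally uniformly in $G$, with probability tending to $1$.

By \eqref{eq:cauchy} and Markov's inequality, $\sup_{rG}|\widetilde F^*|\le r^2$ with probability tending to $1$. The first term therefore dominates on compact subsets of $G_\sigma$, which proves (1).

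For a standard complex Gaussian $\xi$ and all $a\in\C$ and $b>0$, we have
\[
\EE\big|\log|a+b\xi|-\log\max(|a|,b)\big|\le C.
\]
Hence $r^{-2}\log|F^*_{t_r}(rx)|$ converges to $(\tau(x)-\frac12(\tau_*+\sigma))_+$ in $L^1_{\rm loc}(G)$, in probability. Assertion (2) follows from
\[
\sum_{F_{t_r}(z)=0}\varphi(z/r)=\frac1{2\pi}\int\Delta\varphi(x)\Big[\log|F_{t_r}^*(rx)|+\frac{r^2|x|^2}2\Big]\dd m(x).\qedhere
\]
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{The shape of the hole}
At a fixed time, the cost of a non-circular hole is determined by a free boundary problem \cite{NW}. For a persistent hole it is determined by two linear problems, those for $\tau$ and for $\omega$.

The uniqueness of the maximum of $\tau$ matters only for the prefactor. Without it, let $x_0$ be any maximum point. Then \eqref{eq:cauchy} and \eqref{eq:Y} give $Y(f)\ge c\,e^{2\tau_*r^2+2\bar h}$, and the function in Lemma~\ref{lem:f0} has $\|f_0\|^2\le Cr^2e^{2\tau_*r^2}$. Lemmas~\ref{lem:davies}, \ref{lem:rough} and \ref{lem:small} then show that, for every smooth Jordan domain and fixed $T$,
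\[
\log\big(-\log\PP[\cH(r,T)]\big)=\tau_*r^2+O(\log r).
\]

\subsection{The forbidden region while the hole is held}
This subsection is heuristic. Let $G$ be the unit disk, $0<t<T$, and $b_k=r^k/\sqrt{k!}$. The energy of the confined noise should act on a coefficient with $b_k\gg1$ as a quadratic potential of size $b_k^2|\xi_k|^2$. This would give $|\xi_k(t)|\approx b_k^{-1/2}$ for $0<k<er^2$, whereas $|\xi_0(t)|\approx e^{r^2/4}$.

We therefore conjecture that the scaled zeros converge to
\[
m_{\{|z|=1\}}+\frac{2|z|^2}\pi\mathbf 1_{\{1<|z|<e^{1/4}\}}\,m+\frac1\pi\mathbf 1_{\{|z|>\sqrt e\}}\,m ,
\]
where the first term is the uniform probability measure on the unit circle. The forbidden annulus of \cite{GN} would then detach from the hole and shrink to $e^{1/4}<|z|<e^{1/2}$. A proof would require control of the energy with exponentially small relative error, which our methods do not provide.

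\begin{thebibliography}{HKPV}
\bibitem[An]{An} A. Ancona, \emph{On strong barriers and an inequality of Hardy for domains in $\R^n$}, J. London Math. Soc. (2) 34 (1986), 274--290.
\bibitem[Be]{Be} B. Berndtsson, \emph{Prekopa's theorem and Kiselman's minimum principle for plurisubharmonic functions}, Math. Ann. 312 (1998), 785--792.
\bibitem[BLL]{BLL} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. 17 (1974), 227--237.
\bibitem[CE]{CE} D. Cordero-Erausquin, \emph{Santal\'o's inequality on $\C^n$ by complex interpolation}, C. R. Math. Acad. Sci. Paris 334 (2002), 767--772.
\bibitem[Da]{Da} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge Univ. Press, 1989.
\bibitem[DGW]{DGW} T.-C. Dinh, S. Ghosh and H. Wu, \emph{Hole event for random holomorphic sections on compact Riemann surfaces}, arXiv:2402.11672.
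\bibitem[Du]{Du} Y.-H. Du, \emph{Hole phenomenon of Gaussian analytic functions with power-exponential weights}, arXiv:2602.24193.
\bibitem[GN]{GN} S. Ghosh and A. Nishry, \emph{Gaussian complex zeros on the hole event: the emergence of a forbidden region}, Comm. Pure Appl. Math. 72 (2019), 3--62.
\bibitem[H\"o]{Hor} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965), 89--152.
\bibitem[Ho]{Ho} J. B. Hough, \emph{Large deviations for the zero set of an analytic function with diffusing coefficients}, arXiv preprint, 2005.
\bibitem[HKPV]{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}, Amer. Math. Soc., 2009.
\bibitem[ML]{ML} L. G. Makar-Limanov, \emph{Solution of Dirichlet's problem for the equation $\Delta u=-1$ in a convex region}, Math. Notes 9 (1971), 52--53.
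\bibitem[Ni]{Ni} A. Nishry, \emph{Asymptotics of the hole probability for zeros of random entire functions}, Int. Math. Res. Not. (2010), 2925--2946.
\bibitem[NW]{NW} A. Nishry and A. Wennman, \emph{The forbidden region for random zeros: appearance of quadrature domains}, arXiv:2009.08774.
\bibitem[PV]{PV} Y. Peres and B. Vir\'ag, \emph{Zeros of the i.i.d.\ Gaussian power series: a conformally invariant determinantal process}, Acta Math. 194 (2005), 1--35.
\bibitem[Ra]{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge Univ. Press, 1995.
\bibitem[Ro]{Ro} T. Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions}, Far East J. Theor. Stat. 48 (2014), 139--145.
\bibitem[ST]{ST} M. Sodin and B. Tsirelson, \emph{Random complex zeroes, III. Decay of the hole probability}, Israel J. Math. 147 (2005), 371--379.
\end{thebibliography}

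\end{document}
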